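# Summability and analyticity for the level set equation near a maximum

Claude

*Autonomous unpublished manuscript*

**Abstract.** The arrival time of mean curvature flow on a convex domain has an asymptotic expansion at its maximum, with fractional powers and logarithms. We show that, in every dimension, an explicit summation of this expansion recovers the arrival time exactly on the whole domain. The expansion satisfies Gevrey estimates, and it converges when it contains no logarithms. As a consequence, an arrival time that is smooth at its maximum is real analytic.

## 1. Introduction

Let $\Omega\subset\mathbb R^{n+1}$, $n\ge1$, be a smooth bounded convex domain. Its *arrival time* $t$ solves
$$|\nabla t|\operatorname{div}\frac{\nabla t}{|\nabla t|}=-1\ \text{ in }\Omega,\qquad t=0\ \text{ on }\partial\Omega .$$
The level sets of $t$ move by mean curvature and shrink to the point where $t$ attains its maximum $T$. We place this point at the origin and write
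$$U=T-t,\qquad x=ry\quad(y\in S^n,\ |y|=1),\qquad \omega_l=l+\frac{l(l-1)}n-2 .$$

### Known results

Huisken [Hu2] proved that $t\in C^2$, and Kohn and Serfaty [KS] that $t\in C^3$ when $n=1$. For $n\ge2$, Šešum [Se] showed that $C^3$ regularity can fail, and Sun and Xue [SX] that it fails generically.

Strehlke [St1, St2] proved that, unless $\Omega$ is a ball, there are $k\ge2$, $\sigma>0$ and a nonzero spherical harmonic $P$ of degree $k$ with
$$U(ry)=\frac{r^2}{2n}-r^{2+\omega_k}P(y)+O(r^{2+\omega_k+\sigma}).\tag{1.1}$$
He also showed that every $P$ occurs. Throughout, $k$ denotes this degree and $\omega=\omega_k\ge 2/n$. For a ball we take $k=2$.

The strongest previous results are due to Huang and Zhu [HZ1, HZ2]. They expand the rescaled flow to every finite order, with derivative estimates. For the arrival time this gives an asymptotic series
$$U\sim\sum_{j\ge 2n}U_j,\qquad U_j(ry)=r^{j/n}Q_j(\log r,y),\tag{1.2}$$
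with polynomials $Q_j(\ell,y)$. We rederive it in §3 in the form we need. They deduce the optimal regularity: $C^{2,2/n}$ for $n\ge2$, and $C^{24,\alpha}$ for all $\alpha<1$ when $n=1$, where a logarithm can appear at order $25$. They also prescribe finitely many higher modes, and construct non-smooth solutions with any given leading term (1.1) [HZ1, Theorem 1.4].

All these expansions are statements at a fixed finite order, with no control as the order tends to infinity.

### New results

For $\varepsilon>0$ and $\operatorname{Re}p>0$ let $\varphi_\varepsilon(p)=\exp(-\varepsilon p^{1+\varepsilon})$. Define $U_j^\varepsilon=\varphi_\varepsilon(r\partial_r)U_j$ by the finite sum
$$U_j^\varepsilon(ry)=r^{j/n}\sum_{\nu\ge0}\frac{\varphi_\varepsilon^{(\nu)}(j/n)}{\nu!}\,(\partial_\ell^\nu Q_j)(\log r,y).$$

**Theorem 1.** *Let $\Omega\subset\mathbb R^{n+1}$ be any smooth bounded convex domain.*

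**(a) Exact formula.** *For every $x\in\Omega\setminus\{0\}$,*
$$t(x)=T-\lim_{\varepsilon\downarrow0}\ \sum_{j\ge2n}U_j^\varepsilon(x),$$
*and the series converges absolutely for each $\varepsilon>0$.*

**(b) Gevrey estimates.** *For each $m$ there are $C,r_0>0$ such that, for all $N\ge1$, $|\gamma|\le m$ and $0<|x|\le r_0$,*
$$|x|^{|\gamma|}\,\Big|\partial^\gamma\Big(U-\sum_{j<N}U_j\Big)(x)\Big|\le C^N\big(N^{1/\omega}|x|\big)^{(N-1/2)/n}.$$
*For a suitable $N=N(|x|)$ the right side is $O(\exp(-c|x|^{-\omega}))$ with $c>0$. Moreover $|Q_j(0,y)|\le C^jj^{\,j/(n\omega)}$.*

**(c) Convergence.** *There are $C,r_0>0$ with the following property. If $y\in S^n$ and $Q_j(\ell,y)$ is independent of $\ell$ for every $j$, then $|Q_j(0,y)|\le C^j$ and $U(ry)=\sum_jU_j(ry)$ for $0<r\le r_0$.*

**Theorem 2.** *If $t$ is $C^\infty$ near its maximum, then $t$ is real analytic in $\Omega$. It suffices that $r\mapsto t(ry)$ be $C^\infty$ in a two-sided neighbourhood of $r=0$ for a set of directions $y$ of positive measure.*

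Neither the hypothesis nor the conclusion can be improved in the obvious way. The non-smooth examples of [HZ1] have arbitrarily large $k$, and by Theorem 1(b) they are $C^m$ for $m<2+\omega_k$. So no finite order of differentiability suffices. On the other hand, smoothness does not force roundness in general: the Angenent oval in the plane has $t=T+\log\cos x_1-\log\cosh x_2$.

Strehlke's unique continuation theorem [St2] compares $t$ with the arrival time of a ball. Theorem 1 compares any two solutions, along a single ray.

**Corollary 3.** *Let $U,\tilde U$ correspond to smooth bounded convex domains $\Omega,\tilde\Omega$, both with maximum point $0$. Suppose $U-\tilde U$ vanishes to infinite order along a sequence of nonzero points tending to $0$ on a ray from $0$. Then $U=\tilde U$ on the part of this ray in $\Omega\cap\tilde\Omega$. If this holds for a set of rays of positive measure, then $U=\tilde U$ on $\Omega\cap\tilde\Omega$.*

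In $\mathbb R^3$ we can also treat mean convex domains. There a $C^2$ arrival time may attain its maximum along a closed curve [CM2].

**Theorem 4.** *Let $\Omega\subset\mathbb R^3$ be a bounded domain with smooth, connected, mean convex boundary. If its arrival time is $C^4$, then it has exactly one critical point, a nondegenerate maximum. If it is $C^\infty$, then it is real analytic near that point.*

We do not decide whether the unsummed series (1.2) can diverge when logarithms are present, and we do not claim that the exponent in (b) is optimal.

### Method

The rescaled flow continues in complex time to a region $|\operatorname{Im}s|<ce^{\omega\operatorname{Re}s}$. This region is so wide that a bounded holomorphic function on it is determined by its expansion. That principle is Ilyashenko's, from his work on Dulac maps [Il]. In §4 we prove a quantitative version, using a summation method of Lindelöf type [Ha]. Expansions like (1.2) for parabolic equations go back to Foias and Saut [FS].

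## 2. The rescaled flow

By [GH, Hu1], the level sets $\{t=\tau\}$, $0<\tau<T$, are smooth and strictly convex. After division by $\sqrt{2n(T-\tau)}$ they converge in $C^\infty$ to the unit sphere. Write them as $\{e^{\psi(\tau,y)}y:y\in S^n\}$. Then $\partial_\tau\psi<0$ and, with derivatives taken on $S^n$,
$$\partial_\tau\psi=G(\psi):=e^{-2\psi}\Big(\Delta\psi-\frac{\nabla^2\psi(\nabla\psi,\nabla\psi)}{1+|\nabla\psi|^2}-n\Big).$$

It is well known that $t$ is real analytic in $\Omega\setminus\{0\}$. We recall the proof by Angenent's parameter trick [An]. Fix $0<\tau_0<\tau_0+\tau_1<T$. For $\lambda$ near $1$ and $Z\in\mathfrak{so}(n+1)$ near $0$, the function $\chi(\tau,y)=\psi(\tau_0+\lambda\tau,e^{\tau Z}y)$ solves $\partial_\tau\chi=\lambda G(\chi)+Z\chi$ on $[0,\tau_1]$, with fixed initial value. By Schauder theory and the analytic implicit function theorem, $\chi(\tau_1,y)$ is analytic in $(\lambda,Z)$. Hence $\psi$ is analytic, and so is $t$ because $\partial_\tau\psi\ne0$.

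Put $\tau=T-e^{-2s}/(2n)$ and $u=\psi+s$. Then $u(s)\to0$ in $C^\infty(S^n)$ as $s\to\infty$, and
$$\partial_su+Au=\mathcal N(u),\qquad A=-\tfrac1n\Delta-2,\tag{2.1}$$
where
$$\mathcal N(u)=1-e^{-2u}-2u+\frac{e^{-2u}-1}{n}\Delta u-\frac{e^{-2u}}n\,\frac{\nabla^2u(\nabla u,\nabla u)}{1+|\nabla u|^2}.$$
Let $E_l$ be the space of complex spherical harmonics of degree $l$, and $\pi_l$ the projection onto it. On $E_l$ we have $A=\omega_l\in\frac1n\mathbb Z$. Here $\omega_0=-2$, $\omega_1=-1$ and $\omega_2=2/n$.

Let $Z,Z'$ range over the rotation fields $y_a\partial_b-y_b\partial_a$, $a<b$. Then
$$\Delta u=\sum Z^2u,\qquad|\nabla u|^2=\sum(Zu)^2,\qquad\nabla^2u(\nabla u,\nabla u)=\sum Zu\,Z'u\,ZZ'u .$$
So $\mathcal N(u)$ is a convergent power series in the finitely many quantities $u,Zu,ZZ'u$, with constant coefficients and no terms of degree less than two. This also defines $\mathcal N$ on small complex-valued functions.

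### Function spaces

For $b\in\mathbb R$ and $M\ge1$ consider the closed sector
$$S=S(b,M)=\{b+\zeta:\ |\zeta|\le M\operatorname{Re}\zeta\}.$$
Thus $S(b,1)=[b,\infty)$. Let $X^m(S)$ be the Banach space of series $f=\sum f_l$, with $f_l:S\to E_l$ continuous and holomorphic in the interior of $S$, such that
$$\|f\|_m=\sum_{l\ge0}(1+l)^m\sup_{s\in S}\|f_l(s)\|_{L^2}<\infty .$$
Placing the supremum inside the sum is a device of Chemin and Lerner [CL].

Each $Z$ preserves $E_l$, and for $h\in E_l$,
$$\|Zh\|_{L^2}\le C(1+l)\|h\|_{L^2},\qquad\|h\|_{L^\infty}\le C(1+l)^{(n-1)/2}\|h\|_{L^2}.$$
Hence $\sup_S\|f(s)\|_{C^m}\le C\|f\|_{m+n}$. Conversely, $\|f\|_m\le C\sup_S\|f(s)\|_{C^{m+3}}$.

Define a right inverse $K$ of $\partial_s+A$ by
$$(Kf)_l(s)=\int_b^se^{-\omega_l(s-z)}f_l(z)\,dz\quad(l\ge2),\qquad(Kf)_l(s)=-\int_0^\infty e^{\omega_l\xi}f_l(s+\xi)\,d\xi\quad(l=0,1).$$

**Lemma 2.1.** *For $m\ge n$ there are $C,\delta>0$, independent of $b$ and $M$, such that*
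$$\|Kf\|_{m+2}\le CM\|f\|_m,$$
*and, whenever $\|f\|_{m+2},\|g\|_{m+2}\le\delta$,*
$$\|\mathcal N(f)-\mathcal N(g)\|_m\le C(\|f\|_{m+2}+\|g\|_{m+2})\|f-g\|_{m+2}.$$

*Proof.* On the segment from $b$ to $s$ we have $\operatorname{Re}(s-z)\ge|s-z|/M$. For $l\ge2$ this gives $\sup\|(Kf)_l\|\le M\omega_l^{-1}\sup\|f_l\|$, and $\omega_l\ge c(1+l)^2$. The modes $l=0,1$ are immediate.

If $l\le l'$, then $E_lE_{l'}\subset\bigoplus_{|d-l'|\le l}E_d$. Therefore
$$\|f_lg_{l'}\|_m\le C(2l+1)(1+l')^m(1+l)^{(n-1)/2}\sup\|f_l\|_{L^2}\sup\|g_{l'}\|_{L^2}.$$
Since $m\ge(n+1)/2$, summing gives $\|fg\|_m\le C\|f\|_m\|g\|_m$. The operators $Z$ and $ZZ'$ map $X^{m+2}$ boundedly to $X^m$. The second estimate now follows from the power series for $\mathcal N$. ∎

Since $u$ is bounded and $\omega_0,\omega_1<0$, solving (2.1) mode by mode on $[b,\infty)$ gives
$$u=H_b+K\mathcal N(u),\qquad H_b(s)=\sum_{l\ge2}e^{-\omega_l(s-b)}\pi_lu(b).\tag{2.2}$$

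## 3. Expansion and continuation to complex time

The expansion in the next lemma is that of [HZ2], in different coordinates. We include a short proof, which also gives the information we need about the coefficients.

**Lemma 3.1.** *There are polynomials $a_j(s)$, $j\ge1$, whose coefficients are finite sums of spherical harmonics, such that for all $J,m$,*
$$\Big\|u(s)-\sum_{j\le J}e^{-js/n}a_j(s)\Big\|_{C^m}=O(e^{-(J+1/2)s/n})\qquad(s\to+\infty).\tag{3.1}$$
*Moreover $\|u(s)\|_{C^m}=O(e^{-\omega s})$. If $\omega\ge k$, then*
$$\pi_la_j=0\quad\text{for }l>j/n.\tag{3.2}$$

*Proof.* For $m\ge n$ let $\Lambda(b)$ be the norm of $u$ in $X^{m+2}([b,\infty))$. Then $\Lambda(b)\to0$. Restricting (2.2) to $[b+1,\infty)$ gives
$$\Lambda(b+1)\le e^{-2/n}\Lambda(b)+C\Lambda(b)^2.$$
Thus $\Lambda(b)=O(e^{-3b/(2n)})$, which is (3.1) for $J=1$ with $a_1=0$.

Let $h_j(s)$ be the coefficient of $e^{-js/n}$ in the formal series $\mathcal N(\sum_\nu e^{-\nu s/n}a_\nu)$. It involves only $a_1,\dots,a_{j-1}$. Suppose that (3.1) holds for $J$ and that
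$$(\partial_s+A-j/n)a_j=h_j\tag{3.3}$$
for $j\le J$. For every constant $c$, the operator $\partial_s+c$ is surjective on polynomials. So we can choose $a_{J+1}$ of the required form solving (3.3).

Put $w=u-\sum_{j\le J+1}e^{-js/n}a_j$ and $\kappa=(J+3/2)/n$. Since $\mathcal N$ vanishes to second order, $(\partial_s+A)w=O(e^{-\kappa s})$ in every $C^m$. Also $|\omega_l-\kappa|\ge1/(2n)$ for all $l$. Integrate the modes with $\omega_l>\kappa$ forward from a fixed time, and the others backward from infinity. This gives, in every $C^m$,
$$w=\sum_{\omega_l<\kappa}e^{-\omega_ls}P_l+O(e^{-\kappa s}),\qquad P_l\in E_l .$$
As $w=O(e^{-(J+1/2)s/n})$, only a term with $\omega_l=(J+1)/n$ can be present. Adding it to $a_{J+1}$ preserves (3.3) and completes the induction.

On the level set with parameter $s$ we have $2nU/r^2=e^{-2u}$. So (1.1) gives $\|u\|_{C^0}=O(e^{-\omega s})$. Hence $a_j=0$ for $j<n\omega$, and $a_{n\omega}$ is independent of $s$. The bound in $C^m$ follows from (3.1).

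Finally let $\omega\ge k$. We prove (3.2) by induction on $j\ge n\omega$. For $l>j/n$, the induction hypothesis gives $\pi_lh_j=0$. By (3.3), the polynomial $\pi_la_j$ then vanishes unless $\omega_l=j/n$. In that case $l\ge k$, so $\omega_l-l\ge\omega_k-k\ge0$. This contradicts $l>j/n$. ∎

For $a\in\mathbb R$ and $c>0$ set
$$D(a,c)=\{\sigma+i\theta:\ \sigma>a,\ |\theta|<ce^{\omega\sigma}\}.$$

**Proposition 3.2.** *For each $m$, $u$ extends to a holomorphic map from some $D(a,c)$ to $C^m(S^n;\mathbb C)$, with $\|u(s)\|_{C^m}\le Ce^{-\omega\operatorname{Re}s}$.*

*Proof.* We work in $X=X^{m+n+2}(S(b,M))$, with $b$ large. By Lemma 3.1 there is $C_1$ such that $\rho=C_1e^{-\omega b}$ has two properties: $\|H_b\|_X\le\rho/2$ for every $M$, and $\|u\|_X\le\rho$ when $M=1$.

By Lemma 2.1, the map $f\mapsto H_b+K\mathcal N(f)$ has Lipschitz constant at most $CM\rho$ on the closed ball of radius $\rho$. So there is $c_1>0$ such that it maps this ball to itself, with Lipschitz constant at most $1/2$, whenever
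$$1\le M\le M_b:=c_1e^{\omega b}.$$
Take the fixed point for $M=M_b$. Its restriction to $[b,\infty)$ is the unique fixed point for $M=1$, which is $u$ by (2.2). Thus $u$ extends to $S(b,M_b)$, with $C^m$ norm at most $Ce^{-\omega b}$.

Any two of these sectors meet in a convex set containing a real half-line, so the extensions agree. If $\sigma$ is large and $|\theta|<\frac12c_1e^{\omega(\sigma-1)}$, then $\sigma+i\theta$ lies in the interior of the sector with $b=\sigma-1$. This gives both the domain and the bound. ∎

We now transfer this to the arrival time.

**Proposition 3.3.** *For each $m$, the function $f(z)=U(e^{-z}\,\cdot\,)$ extends to a bounded holomorphic map from some $D(a',c')$ to $C^m(S^n;\mathbb C)$. As $z\to+\infty$ along the real axis it has an expansion of the type (3.1). If $\omega\ge k$, the coefficients satisfy (3.2).*

The coefficient of $e^{-jz/n}$ in this expansion is the polynomial $Q_j(-z,\cdot)$ of (1.2).

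*Proof.* For real $z$ and $v$, the point $e^{-z}y$ lies on the level set with parameter $s=z+v$ exactly when $v=u(z+v,y)$. In that case
$$U(e^{-z}y)=e^{-2z}e^{-2v}/(2n).\tag{3.4}$$

Choose $a',c'$ so that the closed unit disc about each $z\in D(a',c')$ lies in $D(a,c)$. Cauchy's estimate gives $\|\partial_s^\nu u(z)\|_{C^m}\le C\nu!\,e^{-\omega\operatorname{Re}z}$. Give $C^m$ a submultiplicative norm and define
$$\Phi_z(v)=\sum_{\nu\ge0}\frac{\partial_s^\nu u(z)}{\nu!}\,v^\nu,\qquad\|v\|_{C^m}\le\tfrac12 .$$
For $a'$ large, $\Phi_z$ maps this ball to itself with Lipschitz constant at most $Ce^{-\omega\operatorname{Re}z}\le1/2$. The iterates $v_0=0$, $v_{d+1}=\Phi_z(v_d)$ are holomorphic in $z$ and are $O(e^{-\omega\operatorname{Re}z})$. They converge uniformly to a fixed point $v(z)$, and $v-v_d=O(e^{-d\omega\operatorname{Re}z})$. For real $z$ the fixed point is real, so (3.4) gives the extension.

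Let $\mathcal A$ be the class of functions that have, on the real axis, an expansion of type (3.1) in $C^m$, subject to (3.2) if $\omega\ge k$. This class is an algebra. It contains every function that can be approximated to every exponential order by its elements.

All $s$-derivatives of $u$ are bounded for large real $s$. By interpolation, (3.1) may therefore be differentiated term by term, so $\partial_s^\nu u\in\mathcal A$. Truncating the series $\Phi_z$ shows inductively that $v_d\in\mathcal A$. Hence $v$, $e^{-2v}-1$ and $f$ belong to $\mathcal A$. ∎

## 4. A summation theorem in one variable

Put $R_N=(N-\frac12)/n$. If $q$ is a polynomial and $\chi$ is holomorphic near $\mu$, write
$$\chi(-\partial)\big[e^{-\mu z}q(z)\big]=e^{-\mu z}\sum_{\nu\ge0}\frac{\chi^{(\nu)}(\mu)}{\nu!}(-\partial_z)^\nu q(z).$$

**Proposition 4.1.** *Let $f$ be holomorphic on $D(a,c)$ with values in a Banach space, and let $\|f\|\le C_0$. Suppose there are $g_j(z)=e^{-jz/n}q_j(z)$, $j\ge1$, with $q_j$ polynomials, such that for each $N\ge1$*
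$$f(z)-\sum_{j<N}g_j(z)=O(e^{-R_Nz})\qquad\text{as }z\to+\infty\text{ in }\mathbb R.$$
*Then the following hold, with $b_0$ and $C$ depending only on $a,c,\omega,n,C_0$.*

1. *For $N\ge1$, $\operatorname{Re}z\ge b_0$ and $|\operatorname{Im}z|\le2\pi n$,*
$$\Big\|f(z)-\sum_{j<N}g_j(z)\Big\|\le C^N\big(N^{1/\omega}e^{-\operatorname{Re}z}\big)^{R_N}.$$
2. *For each real $z$ there is $C_z$ with $\|g_j(z)\|\le C_z^jj^{\,j/(n\omega)}$. The series $\sum_j\varphi_\varepsilon(-\partial)g_j(z)$ converges absolutely for each $\varepsilon>0$.*
3. *If $f$ continues analytically along the real half-line $[z_0,\infty)$, then*
$$f(z_0)=\lim_{\varepsilon\downarrow0}\sum_j\varphi_\varepsilon(-\partial)g_j(z_0).$$
4. *If all $q_j$ are constant, then $\|q_j\|\le C^j$ and $f(z)=\sum_jg_j(z)$ for real $z>b_0$.*

*Proof.* After a real translation we may assume that $f$ is holomorphic and bounded by $C_0$ near
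$$D=\{\sigma+i\theta:\ \sigma\ge0,\ |\theta|\le(2/\omega)e^{\omega\sigma}\}.$$
Since $e^{\omega\xi}\ge\omega\xi$, the set $D$ contains the sector $\{b+\xi+i\theta:\ \xi\ge0,\ |\theta|\le2e^{\omega b}\xi\}$ for every $b\ge0$.

**Step 1: the Laplace transform.** For $\operatorname{Re}p<R_1$ let
$$F(p)=\int_0^\infty e^{pz}f(z)\,dz .$$
The transform of $z^de^{-\mu z}$ is $d!/(\mu-p)^{d+1}$. Subtracting terms of the expansion therefore shows that $F$ extends meromorphically to $\mathbb C$, with poles only at the points $j/n$, $j\ge1$. The same formula gives
$$\operatorname*{Res}_{p=j/n}\ \chi(p)e^{-pz}F(p)=-\chi(-\partial)g_j(z).\tag{4.1}$$

**Step 2: a bound off the real axis.** We claim that
$$\|F(\alpha+i\beta)\|\le C\Big(2+\frac{\alpha+1}{|\beta|}\Big)^{1+\alpha/\omega}\qquad(\alpha\ge0,\ \beta\ne0).\tag{4.2}$$
Let $\beta>0$; the other case is symmetric. Given $M\ge2$, define $b$ by $e^{\omega b}=M$. Consider the path formed by $[0,b]$ and the ray $b+\xi(1+iM)$, $\xi\ge0$.

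For $p=\alpha+i\beta$ with $\alpha<0<\beta$, Cauchy's theorem lets us compute $F(p)$ along this path. On the ray,
$$|e^{pz}|=e^{\alpha b}e^{-(M\beta-\alpha)\xi}.$$
By analytic continuation, the integral along the path equals $F(p)$ whenever $\beta>0$ and $\alpha<M\beta$. For $\alpha\ge0$ choose $M=2+(\alpha+1)/\beta$. Then $M\beta-\alpha\ge1$, so
$$\|F(p)\|\le C_0e^{\alpha b}(b+1+M)\le CM^{1+\alpha/\omega}.$$

**Step 3: a bound between the poles.** We claim that
$$\|F(p)\|\le C^NN^{R_N/\omega}\qquad\text{on the line }\operatorname{Re}p=R_N.\tag{4.3}$$
Let $h=1/(4n)$. For $|\operatorname{Im}p|\ge h$ the claim follows from (4.2).

The disc $|p-R_N|\le h$ lies in $\operatorname{Re}p>0$ and contains no pole. On it consider
$$W(p)=\Big(1-\frac{(p-R_N)^2}{h^2}\Big)^LF(p),\qquad L=1+\Big\lceil\frac{R_N+h}\omega\Big\rceil .$$
On the boundary circle the first factor has modulus $(2|\beta|/h)^L$, while (4.2) gives $\|F\|\le C(3N/|\beta|)^L$. By continuity and the maximum principle,
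$$\|W\|\le C(6N/h)^L\le C_1^NN^{R_N/\omega}$$
on the disc. On the vertical diameter the first factor is at least $1$. This proves (4.3).

**Step 4: proof of (2).** Apply (4.1) on the rectangle with sides $\operatorname{Re}p=R_j$, $\operatorname{Re}p=R_{j+1}$ and $\operatorname{Im}p=\pm1$. By (4.2) and (4.3), $\|F\|\le C^jj^{\,j/(n\omega)}$ on these sides. Taking $\chi=1$ gives the bound on $g_j$. For large $j$ we have $|\varphi_\varepsilon|\le\exp(-c_\varepsilon j^{1+\varepsilon})$ on the rectangle, with $c_\varepsilon>0$. Taking $\chi=\varphi_\varepsilon$ gives absolute convergence.

**Step 5: inversion.** Let $z_1\le0$ and $0<\eta\le\pi/6$. Suppose that $f$ is bounded and holomorphic near the closed sector $|\arg(z-z_1)|\le2\eta$. This holds, for instance, for $z_1=0$ and $\eta=\pi/6$. Put
$$F_1(p)=F(p)+\int_{z_1}^0e^{pz}f(z)\,dz .$$
The added term is entire, and bounded in $\operatorname{Re}p\ge0$. So $F_1$ satisfies (4.1) and (4.3), with a possibly larger constant.

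The function $F_1$ is the transform of $f$ over $[z_1,\infty)$. Rotating this half-line through the angle $\pm2\eta$, as in Step 2, gives
$$\|F_1(p)\|\le\frac{Ce^{z_1\operatorname{Re}p}}{|p|\sin\eta}\qquad\text{for }\ \frac\pi2-\eta\le|\arg p|\le\frac\pi2 .\tag{4.4}$$
For real $z>z_1$, Fourier inversion expresses $f(z)$ as the principal value of $\frac1{2\pi i}\int_{i\mathbb R}e^{-pz}F_1(p)\,dp$. By (4.4) and Jordan's lemma,
$$f(z)=\frac1{2\pi i}\int_\Gamma e^{-pz}F_1(p)\,dp,\tag{4.5}$$
where $\Gamma$ consists of the rays $\arg p=\pm(\pi/2-\eta)$, oriented upward. This integral converges absolutely.

Let $\Gamma_N$ be obtained from $\Gamma$ by replacing its part in $\operatorname{Re}p<R_N$ with a vertical segment on $\operatorname{Re}p=R_N$. The cycle $\Gamma-\Gamma_N$ winds once clockwise around the points $j/n$ with $1\le j<N$.

**Step 6: proof of (1).** Take $z_1=0$ and $\eta=\pi/6$. By analytic continuation, (4.5) holds for $\operatorname{Re}z>2|\operatorname{Im}z|$. By (4.1),
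$$f(z)-\sum_{j<N}g_j(z)=\frac1{2\pi i}\int_{\Gamma_N}e^{-pz}F(p)\,dp .$$
Let $\operatorname{Re}z\ge4\pi n+1$ and $|\operatorname{Im}z|\le2\pi n$. On $\Gamma_N$ we have $|\operatorname{Im}p|\le2\operatorname{Re}p$, so
$$|e^{-pz}|\le e^{-(\operatorname{Re}z-4\pi n)\operatorname{Re}p}.$$
Use (4.3) on the segment, whose length is at most $4R_N$, and (4.4) on the two rays. This gives (1).

**Step 7: proof of (3).** Choose $z_1\le0$ with $z_1<z_0$ such that $f$ is analytic along $[z_1,\infty)$. For small $\eta$, the sector of Step 5 lies in the union of $D$ and a thin rectangle around $[z_1,1]$ on which $f$ is holomorphic and bounded. So (4.5) holds at $z_0$.

Let $\varepsilon$ be so small that $(1+\varepsilon)(\pi/2-\eta)\le\pi/2-\eta/2$. Then
$$|\varphi_\varepsilon(p)|\le\exp\big(-\varepsilon\sin(\eta/2)|p|^{1+\varepsilon}\big)\le1\qquad\text{for }|\arg p|\le\pi/2-\eta .$$
For fixed $\varepsilon$ this decay dominates the bound $e^{O(N\log N)}$ in (4.3). Together with (4.4), it shows that the integral of $\varphi_\varepsilon e^{-pz_0}F_1$ over $\Gamma_N$ tends to zero as $N\to\infty$. The residue theorem applies because $\varphi_\varepsilon$ is continuous at the vertex $p=0$. It gives
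$$\sum_j\varphi_\varepsilon(-\partial)g_j(z_0)=\frac1{2\pi i}\int_\Gamma\varphi_\varepsilon(p)e^{-pz_0}F_1(p)\,dp .$$
As $\varepsilon\downarrow0$ we have $\varphi_\varepsilon\to1$ pointwise. By dominated convergence and (4.5), the right side tends to $f(z_0)$.

**Step 8: proof of (4).** If the $q_j$ are constant, every $g_j$ has period $2\pi in$. The function
$$\tilde f(z)=f(z+2\pi in)-f(z)$$
is bounded and holomorphic on a smaller domain $D(\tilde a,\tilde c)$. By (1), it decays faster than every exponential on the real axis. Applying (3) to $\tilde f$, whose expansion is zero, gives $\tilde f\equiv0$.

Hence $f(z)=\mathcal F(e^{-z/n})$, where $\mathcal F$ is single-valued, holomorphic and bounded by $C_0$ in the punctured disc of radius $e^{-b_0/n}$. The singularity at $0$ is removable. By uniqueness of asymptotic expansions, the Taylor coefficients of $\mathcal F$ are the $q_j$. Cauchy's estimates finish the proof. ∎

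## 5. Proofs of the results for convex domains

**Proof of Theorem 1.** By Proposition 3.3, Proposition 4.1 applies to $f(z)=U(e^{-z}\,\cdot\,)$ with values in $C^m(S^n;\mathbb C)$. It also applies to each scalar function $U(e^{-z}y)$, with constants independent of $y$. Here $g_j(z)=U_j(e^{-z}y)$ and $-\partial_z=r\partial_r$.

(a) Let $x=ry\in\Omega\setminus\{0\}$. By convexity the segment $(0,x]$ lies in $\Omega\setminus\{0\}$, where $U$ is analytic. So $U(e^{-z}y)$ is analytic along $[-\log r,\infty)$. Apply parts (2) and (3).

(b) Part (1) bounds the remainder and its spherical derivatives of order at most $m$. Cauchy's estimate on unit discs in $z$ bounds their derivatives with respect to $r\partial_r$. The operator $|x|^{|\gamma|}\partial^\gamma$ is a combination of these derivatives with bounded coefficients, which proves the estimate.

Now take $N=\lfloor(\delta/|x|)^\omega\rfloor$ with $\delta>0$ small and fixed. Since $R_N\ge N/(2n)$, the bound is at most $(C\delta^{1/(2n)})^N\le e^{-N}$. The estimate for $Q_j(0,y)$ is part (2) at $z=0$.

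(c) This is part (4). ∎

**Proof of Corollary 3.** Let $y$ be the direction of the ray. A nonzero polynomial in $\log r$ stays bounded away from zero as $r\to0$. So a first $j$ with $Q_j(\cdot,y)\ne\tilde Q_j(\cdot,y)$ would contradict the hypothesis. The two expansions therefore agree along the ray, and Theorem 1(a) gives $U=\tilde U$ there.

A polynomial that vanishes on a subset of $S^n$ of positive measure vanishes on $S^n$. Under the second hypothesis the expansions thus agree in every direction, and Theorem 1(a) applies on every ray. ∎

**Proof of Theorem 2.** We may assume that $\Omega$ is not a ball. For each of the given directions $y$, compare the Taylor series of $r\mapsto U(ry)$ with (1.2) in the directions $y$ and $-y$. We find that

- $Q_j(\cdot,y)=0$ unless $j=nd$ with $d$ an integer;
- $Q_{nd}(\ell,y)$ is independent of $\ell$;
- $Q_{nd}(0,-y)=(-1)^dQ_{nd}(0,y)$.

These are polynomial identities in $y$ on a set of positive measure, so they hold on all of $S^n$.

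Apply them to the term $r^{2+\omega}P(y)$ in (1.1). They show that $2+\omega$ is an integer of the same parity as $k$. So $k(k-1)/n=2+\omega-k$ is a positive even integer, and hence $\omega\ge k$.

By Proposition 3.3, $Q_{nd}$ is then a sum of spherical harmonics of degrees $l\le d$. By the third identity, only $l\equiv d\pmod2$ occur. Thus $p_d:=U_{nd}$ is a homogeneous polynomial of degree $d$ on $\mathbb R^{n+1}$. By Theorem 1(c), $U=\sum p_d$ near $0$, and $|p_d|\le C^d$ on $S^n$.

For real vectors $x,\xi$, the coefficient of $e^{id\theta}$ in the trigonometric polynomial $p_d(x\cos\theta+\xi\sin\theta)$ is $2^{-d}p_d(x-i\xi)$. Therefore
$$|p_d(x-i\xi)|\le(2C)^d\big(|x|^2+|\xi|^2\big)^{d/2}.$$
So $\sum p_d$ converges uniformly in a complex neighbourhood of $0$, and $U$ is analytic at $0$. Analyticity elsewhere was recalled in §2. ∎

## 6. Mean convex domains in $\mathbb R^3$

We use the following result of Colding and Minicozzi [CM1, CM2], stated for $\mathbb R^3$. *Suppose the arrival time $t$ of a smooth closed connected mean convex surface is $C^2$, and let $U=\max t-t$. Then the critical set $\Sigma$ is either a single point, where $\nabla^2U=\frac12I$, or a closed embedded $C^1$ curve, along which $\nabla^2U$ is the orthogonal projection onto the normal plane.*

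**Proof of Theorem 4.** Suppose that $U\in C^4$ and that $\Sigma$ is a curve. We show that its curvature vanishes everywhere, which is impossible for a closed curve.

Choose Euclidean coordinates $(x,y,\zeta)$ centred at a point of $\Sigma$, with the $\zeta$-axis tangent to $\Sigma$. Write $x+iy=\rho e^{i\theta}$ and $\mathcal D=\rho\partial_\rho$. Then
$$U=\tfrac12\rho^2+w,\qquad w=w_3+w_4+o\big(|(x,y,\zeta)|^4\big),$$
where $w_d$ is a homogeneous polynomial of degree $d$.

By the implicit function theorem, $\{U_x=U_y=0\}$ is locally a $C^3$ curve. It contains $\Sigma$, so the two coincide near the origin. After a rotation in $(x,y)$, the curve $\Sigma$ is given by $x=\kappa\zeta^2/2+O(\zeta^3)$, $y=O(\zeta^3)$, where $\kappa$ is its curvature at the origin. Since $\nabla U=0$ on $\Sigma$,
$$w_3=-\tfrac\kappa2x\zeta^2+\zeta\,b_2(x,y)+b_3(x,y),$$
with $b_d$ homogeneous of degree $d$.

The level set equation reads $|\nabla U|^2(\Delta U-1)=\nabla^2U(\nabla U,\nabla U)$, now with Euclidean derivatives. Substituting $U=\rho^2/2+w$ gives
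$$\mathcal Lw+B(w)+(\text{terms cubic in }w)=0,$$
where
$$\mathcal Lw=(\mathcal D+\partial_\theta^2)w+\rho^2w_{\zeta\zeta},\qquad B(w)=w_\zeta^2+2(\mathcal Dw)\Delta w-\mathcal D|\nabla w|^2 .$$
The cubic terms vanish to fifth order. Because $U\in C^4$ and $\nabla U(0)=0$, replacing $w$ by $w_3+w_4$ changes the equation by $o(|(x,y,\zeta)|^4)$. Hence
$$\mathcal Lw_3=0,\qquad\mathcal Lw_4+B(w_3)=0 .$$

The first equation says $(2+\partial_\theta^2)b_2=0$ and $(3+\partial_\theta^2)b_3=\kappa x\rho^2$. Both operators are injective on trigonometric polynomials, so
$$w_3=\tfrac\kappa2\,v,\qquad v=x(\rho^2-\zeta^2).$$
We compute
$$v_\zeta=-2x\zeta,\qquad\mathcal Dv=3x\rho^2-x\zeta^2,\qquad\Delta v=6x,\qquad|\nabla v|^2=\rho^4+8x^2\rho^2-2\rho^2\zeta^2+\zeta^4 .$$
It follows that
$$B(w_3)=\kappa^2\Big[-\tfrac12\rho^4+\big(\tfrac12\rho^4-\rho^2\zeta^2\big)\cos2\theta\Big].$$

The $\cos2\theta$ component of the quartic $w_4$ has the form $(\alpha\rho^4+\beta\rho^2\zeta^2)\cos2\theta$. The operator $\mathcal L$ preserves Fourier modes in $\theta$, and it maps this component to $2\beta(\rho^4-\rho^2\zeta^2)\cos2\theta$. So the second equation requires
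$$2\beta+\tfrac12\kappa^2=0,\qquad2\beta+\kappa^2=0 .$$
Thus $\kappa=0$, as claimed.

Therefore $\Sigma$ is a single point, with $\nabla^2U=\frac12I$ there. For small $\delta>0$ the set $\{U<\delta\}$ is a smooth convex domain, and $\delta-U$ is its arrival time. If $t$ is $C^\infty$, Theorem 2 shows that $t$ is analytic on this set. ∎
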